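\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{Notations}{Notations}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lap}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\title[A cascade of nonlinear quasimodes]{A cascade of nonlinear quasimodes: failure of small data scattering near a stable periodic geodesic}
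\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the defocusing energy-critical wave equation on a class of smooth static spacetimes which are flat outside a ball and have a stable periodic geodesic. We construct complex-valued solutions of arbitrarily small energy which keep almost all of their energy in a shrinking neighbourhood of the geodesic for all positive times. Local energy decay and small data scattering therefore fail, although every linear wave disperses. The solutions pass through an infinite sequence of nonlinear quasimodes of doubling frequency, and their higher Sobolev norms grow at least like a power of time.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behaviour of the defocusing energy-critical wave equation
\begin{equation}\label{nlw}
\begin{cases}
\p_t^2u+Pu+b|u|^4u=0,\qquad u:\RR\times\RR^3\to\CC,\\
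u[0]:=(u,\p_tu)|_{t=0}\in\HH:=\dot H^1\times L^2,
\end{cases}
\end{equation}
in the presence of stable trapping. We use cylindrical coordinates $(y,\theta)$, where $y_1>0$ is the distance to the axis and $y_2$ is the height, and we put $r=|x|=|y|$. The operator is
\[
P=-\p_{y_1}^2-y_1^{-1}\p_{y_1}-\p_{y_2}^2-a(y)\p_\theta^2 .
\]
Let $R>0$ be a small absolute constant, fixed in Lemma \ref{L:mor}, and let $B=\{r\le R\}$. Throughout, $a$ and $b$ are smooth positive functions of $y$ such that
\begin{itemize}
\item[(A1)] $a=y_1^{-2}$ and $b=1$ outside a compact subset of the half disc $\{y_1>0,\ |y|<R\}$;
\item[(A2)] in this half disc $a>1$ except at one point $y^0$, near which $a=1+|y-y^0|^4$.
\end{itemize}
Thus $P$ is a smooth elliptic operator in divergence form, equal to $-\Delta$ outside $B$. One may take $b=1$. For $b=y_1a^{1/2}$, the equation is $\Box_{\mathbf g}u=|u|^4u$ for the static metric $\mathbf g=b(-dt^2+dy^2+a^{-1}d\theta^2)$. The circle $\Gamma=\{y=y^0\}$ carries a stable periodic null geodesic. We write $U_\beta=\{|y-y^0|<\beta\}$ and
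\[
\EE_U(u;t)=\int_U\Big(\tfrac12|\p_tu|^2+\tfrac12|\nabla_yu|^2+\tfrac a2|\p_\theta u|^2+\tfrac b6|u|^6\Big)dx .
\]
The total energy $\EE(u)=\EE_{\RR^3}(u;t)$ is conserved, and solutions of small energy are global. A solution \emph{scatters} if it approaches a linear wave in $\HH$ as $t\to+\infty$.

Scattering for the defocusing quintic equation is known in flat space (Bahouri--Shatah \cite{BS}, Bahouri--G\'erard \cite{BG}) and for small perturbations of the metric (Looi--Tohaneanu \cite{LT}). Lafontaine--Laurent \cite{LL} recently proved it outside two strictly convex obstacles, where one ray is unstably trapped. For small data, scattering follows whenever global Strichartz estimates hold, for instance without trapping \cite{SS}.

Stable trapping destroys these estimates. Still, $P$ has purely absolutely continuous spectrum, so the local energy of every linear wave tends to zero, although the uniform rate is only logarithmic \cite{Bu,Ke}. Whether small nonlinear waves also disperse has, to our knowledge, remained open. The question is a scalar model for the conjectured instability of spacetimes with stable light rings, see Keir \cite{Ke}. Benomio, C\'ardenas-Avenda\~no, Pretorius and Sullivan \cite{BCPS} observed a direct cascade numerically for the cubic equation. The closest rigorous result is due to Kehle--Moschidis \cite{KM}, who prove inflation of Sobolev norms over a finite time for a quasilinear equation on Schwarzschild--AdS. They point out that their method does not apply to power nonlinearities and gives no information after the inflation time.

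We answer the question in the negative. Our starting point is the construction of nonlinear quasimodes by Albin, Christianson, Marzuola and Thomann \cite{ACMT}. They rescale transversally to a stable geodesic, so that the nonlinearity becomes a lower order perturbation of an oscillator. They then absorb its resonant part into the frequency and remove the rest with a corrector. We apply this idea to two quasimodes at once, and let the resonant part move energy from one to the other.

Let $\psi_m(y)e^{im\theta}$ be the $L^2$-normalized linear quasimodes of Lemma \ref{L:lin}. They concentrate within distance $m^{-1/3}$ of $\Gamma$ and have frequency $\omega(m)\sim m$. Our first result is the following.

\begin{theorem}\label{T:0}
Assume {\rm(A1)} and {\rm(A2)}. Let $\delta>0$ be small enough and let $\epsilon>0$. There exist a global solution $u$ of \eqref{nlw} and a time $T_0>0$ with the following properties.
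\begin{itemize}
\item[(i)] Small energy: $\EE(u)\le(1+\epsilon)\delta$.
\item[(ii)] Infinite cascade: for $t\ge T_0$, let $N$ be the power of $2$ with $N\le t^{30/181}<2N$. There are $z_1(t),z_2(t)\in\CC$ with $|z_1|^2+|z_2|^2\ge(1-\epsilon)\delta$ and
\[
\Big\|u[t]-\sum_{k=1,2}z_k\big(\omega(kN)^{-1},i\big)\psi_{kN}e^{ikN\theta}\Big\|_{H^1(B)\times L^2(B)}\le CN^{-4/15}.
\]
\end{itemize}
\end{theorem}

This has the following consequence.

\begin{theorem}\label{T:1}
Assume {\rm(A1)} and {\rm(A2)}. For every $\epsilon\in(0,1)$ there is a global solution of \eqref{nlw} with $0<\EE(u)<\epsilon$ and
\[
\EE_{U_{\beta(t)}}(u;t)\ge(1-\epsilon)\,\EE(u)\quad\text{for all }t\ge0,\qquad \beta(t)=(1+t)^{-1/19}.
\]
In particular, $u$ scatters neither to a solution of $\p_t^2u+Pu=0$ nor to a free wave.
\end{theorem}

The data are more regular than the energy space requires.

\begin{theorem}\label{T:2}
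The solutions in Theorems \ref{T:0} and \ref{T:1} can be chosen so that, for $1<s\le9/8$, we have $u[t]\in\dot H^s\times\dot H^{s-1}$ for all $t$, and $\|u(t)\|_{H^s(B)}\ge c\,t^{(s-1)/7}$ for all large $t$.
\end{theorem}

\begin{remark}
The proof uses that $u$ is complex-valued and that the well in (A2) is quartic. The data are special, and they are not compactly supported, since they contain a small amount of incoming radiation. We make no claim about real-valued solutions, nondegenerate wells, or generic or compactly supported data.
\end{remark}

\begin{remark}
Several other ideas are borrowed. Cascades through a chain of resonant steps go back to \cite{CKSTT}; see \cite{Ch} for infinite cascades on the torus. Resonant exchange between trapped modes and radiation appears in \cite{SW}, and the fact that losses at low frequency can promote a cascade appears in \cite{GG}. A helical vector field is used for the energy estimates in \cite{KM}. Creating a new wave by crossing beams is familiar from inverse problems \cite{KLU}. Solving from infinity and passing to a limit is the method of \cite{Me}.
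\end{remark}

\begin{Notations}
We set $\Box=\p_t^2+P$ and $F(u)=b|u|^4u$. The $L^2(\RR^3)$ norm and product are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. \emph{Mode $m$} means a function $f(y)e^{im\theta}$, and $\Pi_0$ is the projection onto mode $0$. Constants may depend on $a,b,\delta$, but never on the small parameter $h$ or on the choices made in Section \ref{S:ansatz}. We write $A\lap A'$ or $A=\tO(A')$ if $|A|\le C_\epsilon h^{-\epsilon}A'$ for every $\epsilon>0$. Decimal exponents are exact, and they are not optimized.
\end{Notations}

\section{Outline of Proof}

We reverse time and build a cascade towards low frequencies. For $n_0\le n\le\bar n$, with $n_0$ large, put
\[
N=N_n=2^n,\qquad h=h_n=N^{-1/3},\qquad t_n=-h^{-18.1},\qquad I_n=[t_{n+1},t_n].
\]
We call $I_n$ \emph{stage $n$}; note that $|I_n|\sim h^{-18.1}$. During this stage the energy passes from the quasimode in mode $2N$ to the one in mode $N$. All estimates are uniform in $\bar n$, and we finally let $\bar n\to\infty$.

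In this direction of time, the solution near $\Gamma$ has period $2\pi/N$ in $\theta$ throughout stage $n$. The function $\omega(m)$ is asymptotically convex, and no multiple of $N$ lies strictly between $N$ and $2N$. So in a suitable rotating frame the energy is positive on all nonzero modes, apart from the two quasimodes. This replaces all nonresonance conditions. Mode $0$ solves a flat wave equation and radiates.

The transfer is steered by waves of small total energy, which are placed far away in the initial data. Three short beams cross on $\Gamma$, break the period $\pi/N$ left by the previous stage, and create a small amplitude in mode $N$. A long axisymmetric wave then amplifies it. By finite speed of propagation, these waves can be chosen in response to the past behaviour of the solution near $\Gamma$.

\section{A toy model}

This section is only a guide to the exponents. Let $z_1,z_2$ be the amplitudes of the quasimodes in modes $N$ and $2N$, normalized so that $|z_k|^2$ is an energy. Suppose that an axisymmetric wave equals $\gamma(t)e^{-i\mu t}$ on $\Gamma$, where $\mu=2\omega(N)-\omega(2N)$. Up to constants,
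\[
i\dot z_1=\kappa_1z_1+h^9\,\bar z_1z_2\gamma,\qquad i\dot z_2=\kappa_2z_2+h^9z_1^2\bar\gamma,
\]
with real $\kappa_k=\OO(h^{11})$. The feedback $\gamma=ih^{9.08}z_1^2\bar z_2/|z_1|^2$ gives
\[
\frac{d}{dt}\log|z_1/z_2|=h^{18.08}|z|^2 .
\]
If $|z_1|$ starts above a power of $h$, the transfer takes much less time than $|I_n|$. The energy of the driving wave is at most of order $h^{18.16}|I_n|\sim h^{0.06}$, which is summable in $n$. The beams will produce $|z_1|\gtrsim h^{14.4}$. The main work is to keep the accumulated error in $z_1$ below this size.

\section{Preliminaries}

\subsection{The Cauchy problem}
We use the Strichartz estimate
\begin{equation}\label{str}
\|u\|_{L^5(J;L^{10})}+\sup_{t\in J}\|u[t]\|_\HH\lesssim\|u[t']\|_\HH+\|\Box u\|_{L^1(J;L^2)},\qquad t'\in J .
\end{equation}
It holds for $|J|\le1$ by \cite{Ka}, and for every interval $J$ when $P=-\Delta$.

The usual consequences follow for small energy. Solutions are global, and unique in $C(\RR;\HH)\cap L^5_{\rm loc}L^{10}$. On unit intervals they are bounded in these norms, and they are Lipschitz functions of the data. Higher regularity persists. The cones $\{r\le r_0+t'-t,\ t\le t'\}$ are domains of dependence. Finally, if the data converge weakly in $\HH$, then the solutions converge weakly at each time. Indeed, by Rellich's theorem one can pass to the limit in the equation, and the limit lies in the uniqueness class.

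\subsection{Axisymmetric waves}
On mode $0$ we have $P=-\Delta$. Fix a tube $\Omega=U_\beta\Subset B$ on which $a=1+|y-y^0|^4$, and put
\[
\varpi=\mathbf 1_\Omega\,\big(1+|y-y^0|/h\big)^{-10},\qquad\text{so that }\|\varpi\|\sim h .
\]

\begin{lemma}\label{L:ret}
Let $f$ be axisymmetric and let $q=\Box^{-1}f$ be the retarded solution.
\begin{itemize}
\item[(i)] $\sup_x\|q(\cdot,x)\|_{L^2_t}\lesssim\|f\|_{L^1L^2}$.
\item[(ii)] If $|f|\le\varpi\tilde f$ with $\tilde f$ axisymmetric, then $\sup_x\|q(\cdot,x)\|_{L^2_t}\lap h\|\tilde f\|_{L^2L^2}$.
\item[(iii)] If $|f|\le\varpi\,m(t)$, then $|q|\lap h^2\la r\ra^{-1}\sup m$. For $x\in B$,
\[
|q(t,x)|\lap\min\Big(h^2\sup_{[t-1,t]}m,\ \int_{t-1}^tm\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $4\pi q(t,x)=\int f(t-|x-x'|,x')|x-x'|^{-1}dx'$. For (i), use polar coordinates about $x$, Minkowski's inequality in the source time, and Cauchy--Schwarz on spheres. For (ii) and (iii), note that for $x'\in\Omega$,
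\[
\int|x-x'|^{-1}d\theta'\lesssim\la r\ra^{-1}\log\big(2+|y-y'|^{-1}\big).
\]
The product of this logarithm with $\varpi$ has norm $\tO(h)$ in $L^2(dy')$ and $\tO(h^2)$ in $L^1(dy')$. The bound by $\int m$ follows from polar coordinates and $\varpi\le\mathbf 1_B$.
\end{proof}

\section{Geometry near the stable geodesic}

\subsection{Linear quasimodes}
Let $P_m$ be the operator $P$ on mode $m$ in $B$, with the Neumann condition. Let $\lambda_0<\lambda_1$ be the two lowest eigenvalues of $-\Delta+|y|^4$ on $\RR^2$. The test function $e^{-|y|^2}$ and the inequality $|y|^4\ge2|y|^2-1$ give $\lambda_0\le5/2$ and $\lambda_1\ge4\sqrt2-1$. Fix an axisymmetric cutoff $\chi_\Omega\ge0$, supported in $\Omega$ and equal to $1$ near $\Gamma$.

\begin{lemma}\label{L:lin}
The two lowest eigenvalues of $P_m$ are $m^2+|m|^{2/3}(\lambda_j+o(1))$, $j=0,1$, as $|m|\to\infty$. Let $\omega(m)^2$ be the lowest one, and let $\psi_m$ be $\chi_\Omega$ times the positive ground state, normalized in $L^2(\RR^3)$. For $m=N,2N$ and every $j$,
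\[
\psi_m\lesssim h^{-1}\varpi^j,\qquad\psi_m\gtrsim h^{-1}\text{ on }U_h,\qquad\|(P_m-\omega(m)^2)\psi_m\|=\OO(h^\infty).
\]
\end{lemma}

\begin{proof}
This is the standard analysis of a single well, as in \cite{DS}. After the substitution $y=y^0+|m|^{-1/3}\tilde y$, the operator $|m|^{-2/3}(P_m-m^2)$ converges locally to $-\Delta+|\tilde y|^4$. Its potential is at least $c|\tilde y|^4$ everywhere. By min-max and compactness the low eigenvalues converge, and the rescaled ground states converge locally uniformly. Agmon's identity with weights $\la\tilde y\ra^j$, followed by interior elliptic estimates in $\tilde y$, gives the decay and the bound on the cutoff error.
\end{proof}

At stage $n$ we set, for $k=1,2$,
\[
\omega_k=\omega(kN),\qquad e_k=\psi_{kN}\,e^{i(kN\theta-\omega_kt)},\qquad\Pi^\perp=1-\Pi_0-\sum_k\la\cdot,e_k\ra e_k .
\]
We also set
\[
D=\frac{\omega_2-\omega_1}{N}\,\frac1i\p_\theta+\mu,\qquad\mu=2\omega_1-\omega_2\sim h,
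\]
so that $De_k=\omega_ke_k$. Let $s_0=1-2^{-1/3}$. Since $\omega_k=kN+\frac12\lambda_0k^{-1/3}h+o(h)$, on mode $kN$ we have, uniformly in $k\ne0$,
\begin{equation}\label{D2}
D^2=k^2N^2+\lambda_0h^{-2}\big(k-s_0k(k-1)+o(1)k^2\big).
\end{equation}
Write $L_B(w)=\int_B\big(|\nabla_yw|^2+a|\p_\theta w|^2-|Dw|^2\big)$.

\begin{lemma}\label{L:gap}
Let $w=\sum_kw_k$ in $B$, with $w_k$ in mode $kN$, and assume $\Pi^\perp w=w$. Then
\[
L_B(w)\ge\frac{\lambda_0}{20}h^{-2}\sum_k\max\big(k(k-1),1\big)\|w_k\|^2_{L^2(B)},\qquad L_B(w)\gtrsim h^4\|\nabla w\|_{L^2(B)}^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L:lin} and \eqref{D2},
\[
P_{kN}-D^2\ge\lambda_0h^{-2}\big(|k|^{2/3}-k+s_0k(k-1)-o(1)k^2\big).
\]
For $k\le-1$ the main term in the bracket is at least $s_0k(k-1)$. For $k\ge3$ it is $k(k-1)$ times
\[
s_0-\frac{1-k^{-1/3}}{k-1}\ge s_0-\frac{1-3^{-1/3}}2>0.052 .
\]
For $k=1,2$ the function $w_k$ is orthogonal to the ground state up to $\OO(h^\infty)\|w_k\|_{L^2(B)}$, and we use $\lambda_1-\lambda_0>\lambda_0/2$. This proves the first bound. It implies $\|Dw\|_{L^2(B)}^2\lesssim h^{-4}L_B(w)$, and hence the second.
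\end{proof}

\subsection{The rotating frame}
The operator $\p_t+iD$ is not timelike for large $r$. We cut it off, and add a Morawetz multiplier to absorb the resulting error. Let $\chi(r)$ and $\eta(r)$ be fixed smooth functions of $r/R$ such that
\begin{itemize}
\item $0\le\chi\le1$, with $\chi=1$ for $r\le2R$ and $\chi=0$ for $r\ge3R$;
\item $\eta=0$ for $r\le R$, $\eta'>0$ on $(R,4R)$, and $\eta=\eta_0$ for $r\ge4R$.
\end{itemize}
Set
\[
Z=i\chi D+\eta\p_r+\tfrac12\eta'+\eta/r,\qquad Y=\p_t+Z,\qquad L=P+Z^2 .
\]
Then $Z$ is antisymmetric and $\Box=Y^2-2ZY+L$. In $B$ we have $Z=iD$. Hence $Ye_k=0$ and $Le_k=\OO(h^\infty)$.

\begin{lemma}\label{L:mor}
Let $\eta_0$, and then $R$, be small enough. Let $w$ be smooth and compactly supported, with $\Pi_0w=0$ and with period $2\pi/N$ in $\theta$ for $r\le1$. Then
\[
\|Zw\|_{L^2(r>R)}\le\tfrac12\|\nabla w\|_{L^2(r>R)},\qquad\Re\la Pw,Zw\ra\ge-\OO(h^\infty)\|\nabla w\|^2 .
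\]
\end{lemma}

\begin{proof}
Let $\nabla'$ denote the angular part of the gradient. In $L^2$ of each sphere, $w$ and $Dw/2$ are bounded by $\p_\theta w$, and so by $r\nabla'w$. This gives the first bound. Integration by parts gives
\[
\Re\la Pw,Zw\ra=\int\Big(\eta'|\p_rw|^2+\frac\eta r|\nabla'w|^2-\frac14\Delta\big(\eta'+\tfrac{2\eta}r\big)|w|^2+\chi'\Re\big(\p_rw\,\overline{iDw}\big)\Big).
\]
The last term contributes at most $C\int_{2R<r<3R}|\nabla w|^2$, with $C$ absolute. In that region $\eta'$ and $\eta/r$ are at least $c\eta_0/R$. So half of the first two terms absorbs it when $R$ is small.

The third term is supported in $R\le r\le4R$. Since $\eta$ is monotone, interpolation on $(-\infty,r]$ gives $|\eta^{(j)}|\le C_{j,\epsilon}\eta^{1-\epsilon}$. The coefficient of this term is therefore bounded by $N\eta+\OO(h^\infty)$. We conclude because $\|\p_\theta w\|\ge N\|w\|$ on these spheres.
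\end{proof}

\section{The nonlinear Ansatz}\label{S:ansatz}

\subsection{The driving wave}
On each stage choose a smooth function $\gamma$, supported in $I_n$ at distance at least $1$ from the endpoints, with
\begin{equation}\label{adm}
|\gamma|\le h^{9.08},\qquad|\gamma^{(j)}|\le C_jh^{9.08}\big(h^{11}|\log h|\big)^j .
\end{equation}
Here the $C_j$ are absolute constants, determined by the partition of unity in Lemma \ref{L:drive}. Define $A(t)=e^{-i\mu t}(i\gamma/\mu+\gamma'/\mu^2)$ on each $I_n$, and $A=0$ elsewhere. Let
\[
d(t,x)=\frac{A(t+r)-A(t-r)}{2r}.
\]
Then $\Box d=0$. Since $A'=e^{-i\mu t}(\gamma+\gamma''/\mu^2)$, we have $\|d[t]\|_\HH^2\sim\int|A'|^2\lesssim h_{n_0}^{0.06}$. On $I_n\times B$,
\begin{equation}\label{dloc}
d=e^{-i\mu t}\gamma(t)+\OO\big(h|\gamma(t)|+h^{20.07}\big),\qquad|Y^jd|\lap h^{9.08+11j}.
\end{equation}
For $t\in I_n$ we have $|d|\lesssim h^8/\la r\ra$ if $r\le|t|/2$, and $|d|\lesssim1/r$ otherwise. Hence
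\begin{equation}\label{dstr}
\|d\|^5_{L^5(I_n;L^{10})}\lesssim h^{21.9}.
\end{equation}

\subsection{The beams}
Let $s_n$ be the midpoint of $I_n$. The next lemma is proved in Appendix \ref{A:beams}.

\begin{lemma}\label{L:beams}
There are a constant $C_0$ and smooth functions $S_{n,1},S_{n,2},S_{n,3}$ in mode $N$, compactly supported at each time, with the following properties.
\begin{itemize}
\item[(i)] $S_{n,j}=0$ for $r\le|t-s_n|-C_0+1$. The function $\Box S_{n,j}$ is $\OO(h^\infty)$ in $H^1$, and it vanishes for $t$ outside $J_n:=[s_n-C_0,s_n+C_0]$.
\item[(ii)] For all $t$, and for $\ell=1,2$,
\begin{gather*}
\|S_{n,j}[t]\|_\HH+N^{-1}\|\nabla S_{n,j}[t]\|_\HH\lesssim h^{0.8},\qquad|S_{n,j}|\lesssim h^{2.3},\\
\|S_{n,j}(t)\|_{L^{10}}^5\lesssim h^{13}\la t-s_n\ra^{-2},\qquad\|\varpi S_{n,j}\|_{L^\ell_tL^2_x}\lesssim h^{3.8+1/\ell}.
\end{gather*}
\item[(iii)] Let $\zeta\in\CC$ with $|\zeta|\sim1$. There are unimodular numbers $\alpha_j$ such that $S_n=\sum_j\alpha_jS_{n,j}$ satisfies
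\[
\Big|\int_{J_n}\big\la F(\zeta\omega_2^{-1}e_2+S_n),e_1\big\ra\,dt\Big|\gtrsim h^{14.4}.
\]
\end{itemize}
\end{lemma}

A \emph{control} is a choice, for each stage, of $\gamma$ as in \eqref{adm} and of three unimodular numbers $\alpha_j$. We put $S=\sum_nS_n$. By (ii),
\begin{equation}\label{Sstr}
\|S_n\|^5_{L^5L^{10}}\lesssim h^{13},\qquad\|S-S_n\|^5_{L^5(I_n;L^{10})}\lesssim h^{18.1}.
\end{equation}

\subsection{The solution}
Given a control, let $u$ solve \eqref{nlw} with data $(d+S)[t_{\bar n+1}]+\mathbf v$ at time $t_{\bar n+1}$. Here $\mathbf v$ is a smooth pair in mode $2N_{\bar n}$, supported in $\Omega$ and of energy $\delta+o(1)$. It is specified in Section \ref{S:proofs}. We write
\[
u=d+q+S+v,\qquad q=\Pi_0u-d,\qquad\Pi_0v=0 .
\]
Then $q=-\Box^{-1}\Pi_0F(u)$, the source being switched on at $t_{\bar n+1}$. Finite speed of propagation and uniqueness give two facts.

\smallskip
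\emph{Symmetry.} For $t\in I_n$ and $r\le1$, the functions $u$ and $v$ have period $2\pi/N$ in $\theta$. They have period $\pi/N$ if also $t\le s_n-C_0$.

\smallskip
\emph{Causality.} The solution in $B$ up to time $t$ depends only on the values of $\gamma$ before $t+1$, and on those $S_m$ for which $s_m-C_0<t$.

\smallskip
On $I_n$ we define the amplitudes
\begin{equation}\label{zdef}
z_k=\tfrac12\la\omega_kv+i\p_tv,e_k\ra=\la\omega_kv+\tfrac i2Yv,e_k\ra,\qquad k=1,2 .
\end{equation}
They satisfy
\begin{equation}\label{zdot}
\dot z_k=-\tfrac i2\la F(u),e_k\ra+\OO(h^\infty).
\end{equation}
By symmetry, $z_1=0$ for $t\le s_n-C_0$.

\section{Quasimodes}

In this section $z\in\CC^2$, $|z|\le1$, is a free parameter, and $\p_z$ is the real differential. Let $\KK$ be the class of functions $g(t,z,x)$, $t\in I_n$, which contain only modes $kN$ with $k$ bounded and satisfy
\[
|Y^j\p_z^\alpha g|\lap h^{11j}\varpi^l\qquad\text{for all }j,\alpha\text{ and all }l\ge1 .
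\]
For example, $e_k\in h^{-1}\KK$.

We define an approximate inverse $K$ of $L$ mode by mode. It vanishes on mode $0$. On mode $kN$ with $k\ne0,1,2$, it is $\chi_\Omega(P_{kN}-D^2)^{-1}$. For $k=1,2$, it is $\chi_\Omega$ times the reduced resolvent of $P_{kN}$ at $\omega_k^2$, plus $(2\omega_k)^{-2}\la\cdot,e_k\ra e_k$. These resolvents have norm $\OO(h^2)$ by the proof of Lemma \ref{L:gap}, and $K$ commutes with $Y$. The weighted estimates in the proof of Lemma \ref{L:lin} then give, for $g\in\KK$,
\begin{equation}\label{K}
\begin{gathered}
Kg\in h^2\KK,\qquad\|\nabla Kg\|\lap1,\qquad LKg=\Pi^\perp g+\OO_{L^2}(h^\infty),\\
\la Kg,e_k\ra=(2\omega_k)^{-2}\la g,e_k\ra+\OO(h^\infty).
\end{gathered}
\end{equation}

Put $\NN(V,\xi)=F(V+\xi)-F(\xi)$. The two-term nonlinear quasimode is $V=\phi+\Psi$, where
\[
\phi=\sum_k\frac{z_k}{\omega_k}e_k,\qquad F_0=\NN(\phi,d),\qquad\Psi=-KF_0 .
\]
The resonant part of $F_0$ defines a vector field $X$, and with it a derivative $\TT$:
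\[
X_k(t,z)=-\tfrac i2\la F_0,e_k\ra,\qquad\TT=Y+X\cdot\p_z .
\]
Since $F$ commutes with rotations and with constant phases, $Y$ obeys the chain rule $YF(u)=F'(u)Yu$ in $B$. By \eqref{dloc},
\[
\phi\in h^2\KK,\quad F_0\in h^{10}\KK,\quad\Psi\in h^{12}\KK,\quad X=\OO(h^{11}),\quad\TT\KK\subset h^{11}\KK .
\]

\begin{proposition}\label{P:quasi}
There is $\cR\in h^{20}\KK$ such that
\begin{gather}
\TT^2V-2Z\TT V+LV+(1-\Pi_0)F_0=\cR+\OO_{L^2}(h^\infty),\label{res}\\
\la\omega_kV+\tfrac i2\TT V,e_k\ra=z_k+\tO(h^{28}).\label{Vz}
\end{gather}
\end{proposition}

\begin{proof}
We have $(1-\Pi_0)F_0=\Pi^\perp F_0+2i\sum X_ke_k$. The first term cancels $L\Psi$, and the second cancels $-2Z\TT\phi$. What remains is $\cR=\TT^2V-2iD\TT\Psi\in h^{20}\KK$. By \eqref{K}, $\omega_k\la\Psi,e_k\ra=-iX_k/(2\omega_k)+\OO(h^\infty)$. This cancels $\frac i2\la\TT\phi,e_k\ra$, and it also gives $\la\TT\Psi,e_k\ra=\tO(h^{28})$.
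\end{proof}

\begin{lemma}\label{L:X}
We have $\sum_k(kN/\omega_k)\Re(\bar z_kX_k)=0$. Moreover $X_k=-i\kappa_k(z)z_k+X_k^1$, where $\kappa_k=\OO(h^{11})$ is real and $X^1=0$ if $d$ vanishes in $B$. There is $\Theta(z)\sim|z|^2$ such that, with $\epsilon_\gamma=h^{10}|\gamma|+h^{29.07}$,
\begin{align*}
|X_1^1|&\lesssim(h^9|\gamma|+\epsilon_\gamma)|z_1|,&\Re(\bar z_1X^1_1)&=h^9\Theta\Im(\bar z_1^2z_2\gamma)+\OO(\epsilon_\gamma|z_1|^2),\\
|X_2^1|&\lesssim h^9|\gamma|+\epsilon_\gamma,&\Re(\bar z_2X^1_2)&=-h^9\Theta\Im(\bar z_1^2z_2\gamma)+\OO(\epsilon_\gamma|z_2|).
\end{align*}
\end{lemma}

\begin{proof}
We have $X_k=-i\omega_k\p_{\bar z_k}H$, where $H=\frac16\int_Bb|\phi+d|^6$. The function $H$ is invariant under $z_k\mapsto e^{ik\alpha}z_k$. This gives the first identity, and it shows that $X_1$ is odd in $z_1$. For $d=0$, $H$ is a polynomial in $|z_1|^2$ and $|z_2|^2$, and this defines $\kappa_k$.

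The part of $H$ which is linear in $d$ is $\Re\la\Pi_0F(\phi),d\ra$. With $\phi_k=z_ke_k/\omega_k$,
\begin{equation}\label{Pi0}
\Pi_0F(\phi)=b\big(2|\phi_1|^2+3|\phi_2|^2\big)\phi_1^2\bar\phi_2 .
\end{equation}
Its integral is $h^{12}\Theta z_1^2\bar z_2e^{-i\mu t}$. By Lemma \ref{L:lin}, $\Theta$ is a linear combination of $|z_1|^2$ and $|z_2|^2$ with positive coefficients of size $1$. Now use \eqref{dloc} and $\omega_k=kN(1+\OO(h^4))$. Terms of higher order in $d$ contribute $\OO(h^7\|d\|_{L^\infty(B)}^2)=\OO(\epsilon_\gamma)$ to $X$ and to $\p_zX$.
\end{proof}

\section{Error estimates}

From now on $V$ is evaluated at the amplitudes \eqref{zdef}. On $I_n$ we set
\[
w=v-V,\qquad p=Yv-\TT V,\qquad\rho=\dot z-X,\qquad G=\tfrac12\|p\|^2+\tfrac12\la Lw,w\ra .
\]
By \eqref{res},
\begin{equation}\label{sys}
Yw=p-\p_zV\rho,\qquad Yp=2Zp-Lw-Q,
\end{equation}
where
\[
Q=(1-\Pi_0)(F(u)-F_0)+\cR+\p_z(\TT V)\rho+\OO_{L^2}(h^\infty).
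\]
By \eqref{zdef} and \eqref{Vz},
\begin{equation}\label{orth}
\la w,e_k\ra=-\tfrac i{2\omega_k}\la p,e_k\ra+\tO(h^{31}).
\end{equation}
Lemmas \ref{L:gap} and \ref{L:mor} apply because of the symmetry. Together with \eqref{orth} they give
\begin{equation}\label{coer}
G+h^{50}\gtrsim\|p\|^2+h^{-2}\|w\|_{L^2(B)}^2+h^4\|\nabla w\|^2_{L^2(B)}+\|\nabla w\|^2_{L^2(r>R)} .
\end{equation}
Finally we split the radiation on $I_n$ as
\[
q=q_0+q_1,\qquad q_0=-\Box^{-1}\big(\mathbf 1_{I_n}\Pi_0F_0\big).
\]

\subsection{The remainder}
We say that stage $n$ is \emph{prepared} if two conditions hold. First, at time $t_{n+1}$,
\[
G\le\tfrac14h^{25.56},\qquad\big||z|^2-\delta\big|\le2\sum_{m>n}h_m^2 ,
\]
where the sum is over all integers $m>n$. Second, every earlier stage $m$, $n<m\le\bar n$, was prepared and ended with $|z_2(t_m)|\le2h_m^{10.9}$.

\begin{proposition}\label{P:rem}
Let $n_0$ be large. For any control, if stage $n$ is prepared, then on $I_n$
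\begin{equation}\label{boot}
\begin{gathered}
G\le h^{25.56},\qquad\big||z(t)|^2-|z(t_{n+1})|^2\big|\le h^2,\qquad\|w\|_{L^5L^{10}}\le h^3,\\
\|q_1\|_{L^5L^{10}}\le h^{2.895},\qquad\sup_{x\in B}\|q_1(\cdot,x)\|_{L^2_t}\le h^{12.94}.
\end{gathered}
\end{equation}
Moreover $\|q[t]\|_\HH\lap h^{2.9}$.
\end{proposition}

\begin{proof}
By induction, \eqref{boot} and the consequences drawn below hold on the earlier stages. We assume \eqref{boot} on an initial segment of $I_n$ and improve each bound. All time norms are taken over this segment.

\emph{Step 1: consequences of \eqref{boot}.} By \eqref{coer} and Sobolev's inequality,
\begin{equation}\label{w}
\begin{gathered}
\|p\|\lesssim h^{12.78},\qquad\|w\|_{L^2(B)}\lesssim h^{13.78},\qquad\|\nabla w\|\lesssim h^{10.78},\\
\sum_{j=2}^5h^{10-2j}\|w\|^j_{L^j(B)}\lesssim h^{33.56}.
\end{gathered}
\end{equation}
Lemma \ref{L:ret} gives $|q_0|\lap h^{12}/\la r\ra$. Put $\Xi=|d|+|q_0|+|q_1|+|w|$. By \eqref{dstr} and \eqref{boot},
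\begin{equation}\label{Xi}
\|\Xi^5\|_{L^1L^2}\lesssim h^{14.475},\qquad\|\varpi q_1\|_{L^2L^2}\lesssim h^{13.94},\qquad\|\varpi q_1\|_{L^1L^2}\lesssim h^{4.89}.
\end{equation}
Let
\[
M=\NN(V,d+q_0+w)-F_0+\cR,
\]
and let $M_0$ be its value at $w=0$. Since $|\p_\xi\NN(V,\xi)|\lesssim|V|^4+|\xi|^4$, we have
\begin{equation}\label{M}
\begin{gathered}
|M_0|\lap h^{20}\varpi^2,\qquad|M-M_0|\lap h^8\varpi^2|w|+\Xi^5,\\
|F(u)-F_0+\cR-M|\lap h^8\varpi^2(|q_1|+|S|)+\Xi^5+|S|^5 .
\end{gathered}
\end{equation}
Let $\nu(t)$ be the $L^2$ norm of the last right-hand side. By \eqref{Xi}, \eqref{Sstr}, Lemma \ref{L:beams}(ii) and \eqref{zdot},
\begin{equation}\label{rho}
\int\nu\,dt\lesssim h^{12.8},\qquad|\rho|+\|Q\|\lap h^{21}+\nu,\qquad\int(|\rho|+\|Q\|)\,dt\lap h^{2.9}.
\end{equation}
With the first identity of Lemma \ref{L:X}, this improves the bound on $|z|^2$. It also shows that $z$ varies by $\tO(h^{11})$ over unit times.

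By \eqref{sys}, the pair $(w,p-Zw)$ solves the linear wave system with source $(-\p_zV\rho,\ Z\p_zV\rho-Q)$. This source is $\tO(|\rho|+\|Q\|)$ in $\HH$. So \eqref{str} bounds $w$ in $L^5L^{10}$ by $Ch^{10.78}$ on each unit interval. Summing, we get $\|w\|_{L^5L^{10}}\lesssim h^7$.

\emph{Step 2: the radiation.} By \eqref{Pi0}, \eqref{dloc} and Lemma \ref{L:ret}(iii),
\begin{equation}\label{q0}
|q_0|\lap h^{12}\big(|z_1||z_2|+h^{-2}|\gamma|+h^{11}\big)\qquad\text{in }B .
\end{equation}
The source $\Pi_0F_0$ vanishes near $t_{n+1}$, because there $z_1=0$, and $d=0$ in $B$. So in $B$ we have $Yq_0=-\Box^{-1}\mathbf 1_{I_n}\Pi_0(\TT F_0+\p_zF_0\,\rho)$. The same lemma gives
\begin{equation}\label{Yq0}
\int\|Yq_0\|_{L^\infty(B)}dt\lap h^{23}|I_n|+h^{10}\int|\rho|\,dt\lap h^{4.9}.
\end{equation}
The energy identity then gives $\|q_0[t]\|_\HH^2\lap h^{12}\int\|\p_tq_0\|_{L^\infty(B)}dt\lap h^{6.9}$.

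The function $q_1$ is the sum of two kinds of terms. The first kind are the waves generated by $-\Pi_0(F(u)-F_0)$ on the stages $m\ge n$. On stage $n$, \eqref{M} bounds this source by $\varpi f_1+f_2$, where $f_1,f_2$ are axisymmetric and
\[
\|f_1\|_{L^2L^2}\lap h^{21}|I_n|^{1/2}+h^{12.3}\lap h^{11.95},\qquad\|f_2\|_{L^1L^2}\lap h^{13}.
\]
By the flat estimate \eqref{str}, the resulting wave is $\tO(h^{2.9})$ in energy norm and in $L^5L^{10}$. By Lemma \ref{L:ret}(i) and (ii), it is $\tO(h^{12.95})$ in $L^\infty_xL^2_t$. The earlier stages give the same bounds with $h_m$ in place of $h$, and these sum geometrically.

The second kind are the waves $q_0$ of the stages $m>n$. They are $\tO(h_m^{12}/\la r\ra)$ pointwise and $\tO(h_m^{3.45})$ in energy norm. By Huygens' principle they vanish on $I_n\times B$, unless $m=n+1$ and $t\le t_{n+1}+1$. In that case they are $\tO(h^{22})$ by \eqref{Pi0} and Lemma \ref{L:ret}(iii), since stage $n+1$ ended with $|z_2|\lesssim h^{10.9}$ and $\gamma=0$. This improves both bounds on $q_1$, and it proves the bound on $q[t]$.

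\emph{Step 3: the energy.} From \eqref{sys} and the antisymmetry of $Z$,
\[
\dot G=-\Re\la Q,p\ra-\Re\la w,L\p_zV\rho\ra-\Re\la Pw,Zw\ra .
\]
The last term is at most $\OO(h^\infty)$ by Lemma \ref{L:mor}. We have $\|L\p_zV\|\lap h^{11}$, $\|\p_z\TT V\|\lap h^{14}$ and $\Pi_0p=0$. So \eqref{w}, \eqref{M} and \eqref{rho} give
\[
G(t)\le G(t_{n+1})-\int\Re\la M,p\ra\,dt+\tO(h^{12.78+12.8}).
\]
We substitute $p=Yw+\p_zV\rho$. By \eqref{w} we have $|\la M,\p_zV\ra|\lap h^{24}$, so the second part contributes $\tO(h^{26.9})$.

Pointwise, $M$ is the gradient in $w$ of a real polynomial $W=\Re(M_0\bar w)+W_2+\dots+W_5$. Here $W_j$ has degree $j$ in $w$ and degree $6-j$ in $(V,d+q_0)$, and it vanishes when $V=0$. The polynomial is invariant under a common change of phase of its arguments. Hence $\frac d{dt}\int W\,dx$ equals $\Re\la M,Yw\ra$ plus the terms in which $Y$ falls on $M_0$, $V$, $d$ or $q_0$. By \eqref{rho} and \eqref{Yq0},
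\[
\int\|YM_0\|\,dt\lap h^{13.9},\qquad\int\big\||YV|+|Yd|+|Yq_0|\big\|_{L^\infty(B)}dt\lap h^{-5.1}.
\]
By \eqref{w}, these terms contribute $\tO(h^{13.9+13.78}+h^{33.56-5.1})$, while $\int W\,dx=\tO(h^{34.78})$. Altogether
\[
G(t)\le\tfrac14h^{25.56}+\tO(h^{25.58}),
\]
which improves the remaining bound.
\end{proof}

\subsection{The amplitudes}
The bound \eqref{rho} is too weak when one of the amplitudes is small. We improve it by using the oscillation of $w$. Assume that stage $n$ is prepared, and let $\vartheta_k(t)=\int_{t_{n+1}}^t\kappa_k(z)\,dt'$. We allow elements of $\KK$ to depend smoothly and periodically on $\vartheta$, and we add $\kappa\cdot\p_\vartheta$ to $\TT$.

\begin{lemma}\label{L:avg}
For $g\in\KK$ and every interval $J\subset I_n$,
\[
\int_J\Re\la w,g\ra\,dt=-\int_J\Re\la M_0,Kg\ra\,dt+\OO(h^8).
\]
\end{lemma}

\begin{proof}
Let $\hat g=Kg$. Then $\|\hat g\|\lap h^3$, and along the solution $Y\hat g=\TT\hat g+\p_z\hat g\,\rho$. By \eqref{K} and \eqref{sys},
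\[
\la w,g\ra=\la-Yp+2iDp-Q,\hat g\ra+\sum_k\la w,e_k\ra\la e_k,g\ra+\OO(h^\infty).
\]
We integrate the four terms over $J$, using \eqref{w} and \eqref{rho}.

After an integration by parts, the term with $Yp$ is $\tO(h^{12.78+14}|I_n|)=\tO(h^{8.68})$.

In the term with $2iDp$, write $p=Yw+\p_zV\rho$. By \eqref{K} we have $|\la D\p_zV,\hat g\ra|\lap h^7$, so the second part is $\tO(h^{9.9})$. After an integration by parts, the first part is $\int_J\la w,2iD\TT\hat g\ra\,dt+\tO(h^{13.78})$.

In the term with $Q$, we may replace $Q$ by $M$ at a cost $\tO(h^{15.8})$. Moreover,
\[
M=M_0+\big(F'(V+d)-F'(d)\big)w+\tO\big(h^6|w|(|q_0|+|w|)+\Xi^5\big),
\]
and the last error contributes $\tO(h^{16})$.

For the sum over $k$, use \eqref{orth} and the identity
\[
2i\omega_k\la p,e_k\ra=\tfrac d{dt}\la p,e_k\ra+\la Q,e_k\ra+\OO(h^\infty).
\]
One more integration by parts shows that this sum contributes $\tO(h^{9.9})$.

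Since $F'$ is symmetric for the real inner product, we have proved
\[
\int_J\Re\la w,g\ra\,dt=-\int_J\Re\la M_0,Kg\ra\,dt+\int_J\Re\la w,g^+\ra\,dt+\OO(h^8),
\]
where $g^+=2iD\TT\hat g-(F'(V+d)-F'(d))\hat g\in h^{10}\KK$. For every $g\in\KK$ the right-hand side is $\tO(h^{24}|I_n|)=\tO(h^{5.9})$. Applying this bound to $h^{-10}g^+$ shows that the integral containing $g^+$ is $\tO(h^{15.9})$.
\end{proof}

\begin{proposition}\label{P:mod}
Let stage $n$ be prepared, and let $J\subset[s_n+C_0,t_n]$ be an interval. Then
\begin{align*}
\Big|\int_Je^{i\vartheta_1}\rho_1\,dt\Big|&\lap h^{2.9}\sup_J|z_1|+h^{14.46},\\
\Big|\int_Je^{i\vartheta_2}\rho_2\,dt\Big|&\lap h^{2.9}\sup_J\big(|z_2|+h^{-2}|\gamma|\big)+h^{12.89}.
\end{align*}
\end{proposition}

\begin{proof}
On $J\times B$ we have $S=0$. By \eqref{zdot}, $2i\rho_k=\la A_1+A_2+A_3+A_4,e_k\ra+\OO(h^\infty)$, where
\begin{gather*}
A_1=F(V+d)-F(\phi+d),\qquad A_2=F(V+d+q)-F(V+d),\\
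A_3=F'(V+d)w,\qquad|A_4|\lap h^6|w|(|q|+|w|)+\Xi^5 .
\end{gather*}
We use the following parity rule, in which $d$ and $q$ are regarded as fixed axisymmetric functions. At $z_1=0$, the functions $\phi$, $V$ and $M_0$ are invariant under the rotation by $\pi/N$, whereas $e_1$ changes sign. So a pairing of these functions which is linear in $e_1$ vanishes at $z_1=0$. The bounds below also hold after differentiation in $z$, and therefore such a pairing gains a factor $|z_1|$.

We have $\la A_1,e_k\ra=\tO(h^{21})$, and for $k=1$ we gain $|z_1|$. For $k=2$ the pairing vanishes when $z_2=0$ and $d=0$, because $V$ is then in mode $N$. So we gain $|z_2|+h^{-2}\|d\|_{L^\infty(B)}$. Since $h^{21}|I_n|\sim h^{2.9}$, these terms are acceptable.

Next, $|\la A_2,e_k\ra|\lap h^8\|\varpi q\|+\|\Xi^5\|$. For $k=1$ we gain $|z_1|$, and the time integral is $\tO(h^{2.9})\sup_J|z_1|$. For $k=2$, the stated bound follows from \eqref{q0} and \eqref{Xi}.

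For $A_3$, apply Lemma \ref{L:avg} to $g=h^{-7}F'(V+d)(\lambda e^{-i\vartheta_k}e_k)$, with $\lambda=1$ and $\lambda=i$. Up to $\OO(h^{15})$, the contribution is given by the integrals of $h^7\Re\la M_0,Kg\ra=\tO(h^{31})$. These integrals are $\tO(h^{12.9})$, and for $k=1$ we gain $\sup_J|z_1|$.

Finally, by \eqref{w}, \eqref{Xi} and \eqref{q0},
\begin{align*}
\int_J|\la A_4,e_k\ra|\,dt&\lap h^{5+13.78}\int_J\big(\|\varpi q\|+\|w\|_{L^2(B)}\big)dt+h^{14.475}\\
&\lap h^{13.68}\sup_J|z_1||z_2|+h^{14.46}.\qedhere
\end{align*}
\end{proof}

\section{Proof of the theorems}\label{S:proofs}

\subsection{One stage}
The estimates above hold for every control. By causality, we may therefore choose the control step by step.

\begin{lemma}\label{L:drive}
If stage $n$ is prepared, its control can be chosen so that $|z_2(t_n)|\le2h^{10.9}$.
\end{lemma}

\begin{proof}
\emph{Step 1: breaking the symmetry.} Put $\tau=h^{-11}/|\log h|$ and $\tau_l=s_n+C_0+l\tau$. We take $\gamma=0$ before $\tau_1$. At time $s_n-C_0$ we have $z_1=0$, and $\zeta=z_2(s_n-C_0)$ does not depend on $S_n$. Choose the $\alpha_j$ by Lemma \ref{L:beams}(iii).

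On $J_n\times B$ we have $u=\zeta\omega_2^{-1}e_2+S_n+f$, where $|f|\lap h^{12}\varpi+|q|+|w|$. By \eqref{w} and \eqref{Xi}, removing $f$ changes $\int_{J_n}\la F(u),e_1\ra\,dt$ by at most
\[
Ch^8\|\varpi f\|_{L^1(J_n;L^2)}+C\|\Xi^5\|_{L^1L^2}\lesssim h^{14.475}.
\]
So \eqref{zdot} gives $|z_1(\tau_0)|\gtrsim h^{14.4}$. Also $|z_2(\tau_0)|\sim1$.

\emph{Step 2: the feedback.} Fix a smooth $\chi_1\ge0$, supported in $[-1,1]$, whose integer translates sum to $1$. Let $l_*$ be the first $l\ge0$ for which $|z_2(\tau_l)|\le h^{10.9}$, or $z_1(\tau_l)=0$, or $\tau_{l+5}>t_n$. Define
\[
\gamma(t)=\sum_{0\le l<l_*}\gamma_l\,\chi_1\Big(\frac{t-\tau_{l+2}}\tau\Big),\qquad\gamma_l=ih^{9.08}\,\frac{z_1^2\bar z_2}{|z_1|^2}(\tau_l).
\]
The number $\gamma_l$ affects $\gamma$ only after $\tau_{l+1}$, so the definition is not circular. Clearly \eqref{adm} holds. We claim that on $[\tau_0,\tau_{l_*+3}]$
\begin{equation}\label{boot2}
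|z_1|\ge h^{14.41},\qquad|z_2|\ge\tfrac12h^{10.9},\qquad|\gamma|\le2h^{9.08}|z_2| .
\end{equation}

We argue by continuity. Under \eqref{boot2}, Lemma \ref{L:X} gives $|X^1_k|\lesssim h^{18.08}|z_k|$, and we have $\epsilon_\gamma=o(h^{18.08}|z_2|)$. On an interval $J=[t',t'']$ of length at most $h^{-18.08}$, put
\[
\tilde z_k(t)=(e^{i\vartheta_k}z_k)(t')+\int_{t'}^te^{i\vartheta_k}X_k^1 .
\]
Proposition \ref{P:mod} gives $|e^{i\vartheta_k}z_k-\tilde z_k|\le h^{0.04}\sup_J|z_k|$. By Gronwall's lemma, $|z_k|\sim|z_k(t')|$ and $e^{i\vartheta_k}z_k=(1+o(1))\tilde z_k$ on $J$.

Since $\kappa_k\tau=o(1)$, it follows that $z_k(t)/z_k(t')=1+o(1)$ whenever $|t-t'|\le4\tau$. This improves the last two bounds in \eqref{boot2}. It also shows that
\[
\gamma=(1+o(1))\,ih^{9.08}z_1^2\bar z_2/|z_1|^2\qquad\text{on }[\tau_2,\tau_{l_*}].
\]
For $J\subset[\tau_2,\tau_{l_*}]$, Lemma \ref{L:X} now gives
\[
\frac d{dt}\log|\tilde z_1/\tilde z_2|=h^{18.08}\big(\Theta|z|^2+o(1)\big)\ge ch^{18.08}.
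\]
Thus $\log|z_1/z_2|$ increases over $J$ by at least $ch^{18.08}|J|-o(1)$. Using consecutive intervals of length $h^{-18.08}$, we obtain $|z_1|\gtrsim h^{14.4}$ throughout. This proves \eqref{boot2}.

The same growth shows that $\tau_{l_*}-\tau_0\lesssim h^{-18.08}|\log h|=o(|I_n|)$. So the feedback stops because $|z_2(\tau_{l_*})|\le h^{10.9}$. On $[\tau_{l_*+3},t_n]$ we have $\gamma=0$ and $X^1=0$. Proposition \ref{P:mod} then gives $|z_2(t_n)|\le(1+o(1))h^{10.9}$.
\end{proof}

\begin{lemma}\label{L:next}
If stage $n>n_0$ is prepared and $|z_2(t_n)|\le2h^{10.9}$, then stage $n-1$ is prepared.
\end{lemma}

\begin{proof}
We work at time $t_n$ and mark the objects of stage $n-1$ with a prime, so that $h'=2^{1/3}h$. We have $e_2'=e_1$, hence $z_2'=z_1$. By symmetry $z_1'=0$. This gives the condition on $|z'|^2$.

Near $t_n$ the wave $d$ vanishes in $B$. On mode $N$ we have $K'=K$ and $D'=D$. Therefore $V'$ and $\TT'V'$ are the values of $V$ and $\TT V$ at $(z_1,0)$. By \eqref{D2} and $2^{1/3}(1-s_0)=1$, on mode $kN$,
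\begin{equation}\label{DD}
D'-D=\OO(h|k|),\qquad D^2-D'^2=\lambda_0h^{-2}\big((2^{4/3}-1)s_0k(k-1)+o(1)k^2\big).
\end{equation}
Now $w'-w=V-V'$ and $p'-p=(Z'-Z)v+\TT V-\TT'V'$. It follows that
\[
\|w'-w\|\lesssim h^3|z_2|,\qquad\|L'(w'-w)\|\lesssim h|z_2|,\qquad\|p'-p\|\lesssim h^4\big(|z_2|+\|\nabla w\|\big).
\]
Since $w'-w$ is supported in $B$, \eqref{w} gives
\[
G'=\tfrac12\|p\|^2+\tfrac12\la L'w,w\ra+o(h^{25.56}).
\]
We have $(2^{4/3}-1)s_0<1/3$. So Lemma \ref{L:gap}, \eqref{orth} and \eqref{DD} give $L'_B(w)\le8L_B(w)+o(h^{25.56})$. Outside $B$ the two quadratic forms differ by $o(1)\|\nabla w\|^2_{L^2(r>R)}$. Hence $G'\le10h^{25.56}$. This is less than $\frac14h'^{\,25.56}=2^{6.52}h^{25.56}$.
\end{proof}

\subsection{Proof of Theorems \ref{T:0} and \ref{T:1}}
Take $\mathbf v=(V,\TT V-ZV)$, where $V$ is the quasimode of stage $\bar n$, evaluated at $t=t_{\bar n+1}$ and $z=(0,\sqrt\delta)$. By \eqref{Vz}, stage $\bar n$ is prepared. Lemmas \ref{L:drive} and \ref{L:next} then give a control for which all stages $n_0\le n\le\bar n$ are prepared.

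Call the resulting solution $u^{\bar n}$. Its energy is $\delta+o(1)$, and $|z|^2=\delta+o(1)$ on every stage. Here $o(1)\to0$ as $n_0\to\infty$, uniformly in $\bar n$. On $I_n$,
\[
u^{\bar n}=\phi+\Psi+w+d+q+S,\qquad\p_tu^{\bar n}=\TT V+p-Z(V+w)+\p_t(d+q+S).
\]
By Proposition \ref{P:rem} and Lemma \ref{L:beams},
\begin{equation}\label{final}
\Big\|u^{\bar n}[t]-\sum_kz_k(\omega_k^{-1},-i)e_k\Big\|_{H^1(B)\times L^2(B)}\lesssim h^{0.8}=N^{-4/15}.
\end{equation}

Fix $n_0$ large. Along a subsequence, $u^{\bar n}[t_{n_0}]$ converges weakly in $\HH$. Then $u^{\bar n}[t]\rightharpoonup u^\infty[t]$ for every $t$, where $u^\infty$ solves \eqref{nlw}. The energy bound passes to the limit by lower semicontinuity. So does \eqref{final} at each fixed $t\le t_{n_0}$, after extracting a limit of $z(t)$. The solution $u(t)=u^\infty(-t)$ satisfies Theorem \ref{T:0} with $T_0=|t_{n_0}|$.

For Theorem \ref{T:1}, apply Theorem \ref{T:0} with $\delta<\epsilon/2$ and with $\epsilon/4$ in place of $\epsilon$. At time $t$ the quasimodes have width $h\sim t^{-1/18.1}$. Hence
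\[
\EE_{U_{\beta(t)}}(u;t)\ge(1-\epsilon/4)\delta-o(1)\qquad\text{as }t\to\infty .
\]
Since $\beta$ is decreasing, a large translation in time gives the claim. The local energy of a linear wave tends to zero, so $u$ does not scatter. \qed

\subsection{Proof of Theorem \ref{T:2}}
For $u=u^{\bar n}$ and $\Lambda\ge1$ put
\[
k_\Lambda(t)=\big\|\min(1,\sqrt P/\Lambda)\,(\sqrt Pu,\p_tu)(t)\big\| .
\]
This quantity is conserved by the linear flow. Let $J=[t,t']$ have length at most $1$, and write $\delta_ef=f(\cdot+e)-f$ for $e\in\RR^3$, $|e|\le1/\Lambda$.

Let $\tilde u$ be the solution with data $\mathbf 1_{\sqrt P\le\Lambda}u[t]$. By the local theory, the norms of $u-\tilde u$ and of $\Lambda^{-1}\nabla\tilde u$ in $L^5(J;L^{10})$ are $\OO(k_\Lambda(t)+1/\Lambda)$. The same is then true of $\delta_eu$. Also $\|\delta_eu\|\lesssim1/\Lambda$ and $|V|\le1$. By mollification, $\|\min(1,\sqrt P/\Lambda)f\|$ is bounded by a constant times the average over $e$ of $\|\delta_ef\|$. We apply this to $f=F(u)$ in Duhamel's formula and obtain
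\[
k_\Lambda(t')\le\big(1+C\|u-V\|^4_{L^5(J;L^{10})}\big)k_\Lambda(t)+C/\Lambda .
\]

Divide each stage into intervals $J$ of length about $1$. On $I_n$, the function $u-V-S_n$ is $\OO(h^{2.895})$ in $L^5L^{10}$. By H\"older's inequality and Lemma \ref{L:beams}(ii),
\[
\sum_{J\subset I_n}\|u-V\|^4_{L^5(J;L^{10})}\lesssim|I_n|^{1/5}h^{11.58}+h^{10.4},
\]
which is summable in $n$. So $k_\Lambda(t_{n_0})\lesssim k_\Lambda(t_n)+|t_n|/\Lambda$.

At time $t_n$, the terms $\phi$ and $d$ contribute $\OO(N/\Lambda)$ to $k_\Lambda$. The beams contribute at most $C\sum_mN_m^{-4/15}\min(1,N_m/\Lambda)\lesssim\Lambda^{-4/15}$. All other terms are $\tO(h^{2.9})$ in $\HH$. Choosing $n$ with $h_n\sim\Lambda^{-1/21}$, we get $k_\Lambda(t_{n_0})\lesssim\Lambda^{-0.137}$ as soon as $\bar n\ge n$.

This bound passes to $u^\infty$, for every $\Lambda$. Since $0.137>1/8$, it gives the stated regularity at one time, and hence at all times. Finally, by Theorem \ref{T:0}(ii), $\p_\theta u(t)$ has a component in mode $N$ or $2N$ whose norm in $L^2(B)$ is bounded below. Therefore $\|u(t)\|_{H^s(B)}\gtrsim N^{s-1}\gtrsim t^{(s-1)/7}$. \qed

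\appendix

\section{Three crossing beams}\label{A:beams}

We prove Lemma \ref{L:beams}. Time is measured from $s_n$.

\subsection*{The rays}
A ray with angular momentum $1$ and frequency $\sigma=(|\xi|^2+a(y))^{1/2}$ satisfies
\[
\dot y=\xi/\sigma,\qquad\dot\xi=-\nabla a/(2\sigma),\qquad\dot\theta=a/\sigma .
\]
Hence $\frac{d^2}{dt^2}|y|^2=2-\sigma^{-2}(2a+y\cdot\nabla a)$. The function $2a+y\cdot\nabla a$ has compact support. So $\frac{d^2}{dt^2}|y|^2\ge1$ when $\sigma$ is large, and the ray escapes in both directions of time. It meets $\Gamma$ at most twice, with $\dot y\ne0$. Its angular momentum is not zero, so its distance to the axis is at least $c\la t\ra$.

Fix a large $\sigma$. Choose distinct $\xi^1,\xi^2\in\RR^2$ with $|\xi^1|^2=|\xi^2|^2=\sigma^2-1$ and $\xi^1\cdot\xi^2=(\sigma-1)^2$, and put $\xi^3=\xi^1+\xi^2$. The frequencies $\sigma_j=(1+|\xi^j|^2)^{1/2}$ are $\sigma$, $\sigma$ and $2\sigma-1$. Thus
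\begin{equation}\label{match}
\xi^1+\xi^2-\xi^3=0,\qquad\sigma_1+\sigma_2-\sigma_3=1 .
\end{equation}
After a rotation of the three vectors, we may assume $\xi^3\cdot y^0=0$. We launch three rays from $(y^0,\theta=0)$ with these momenta. By the convexity of $|y|^2$, the third ray meets $\Gamma$ only at $t=0$.

\subsection*{The packets}
We use the standard wave packet construction \cite{Ra,CR}. Along each ray $x(t)=(y(t),\theta(t))$, and on a bounded interval $|t|\le t_*$, it gives a function
\[
f=e^{iN(\theta-\theta(t)+\xi(t)\cdot(y-y(t)))}\,\mathcal A\big(t,\sqrt N(y-y(t)),\sqrt N(\theta-\theta(t))\big)
\]
which is supported near $x(t)$ and satisfies $\Box f=\OO(N^{-\infty})$ with all derivatives. The profile $\mathcal A$ and its time derivatives are bounded in the Schwartz class, uniformly in $N$. At $t=0$ it is the standard Gaussian up to $o(1)$.

Take $t_*$ so large that the rays are outside $\{r\le2\}$ for $|t|\ge t_*$. Continue $f$ beyond $\pm t_*$ as a free wave, and smooth the junction, which costs $\OO(N^{-\infty})$. By Huygens' principle, $f=0$ for $r\le|t|-C$.

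Let $x_*$ and $\xi_*$ be the Cartesian position and momentum of the ray at $t_*$. For $t\ge t_*$, up to a free wave whose data are $\OO(N^{-\infty})$ in the Schwartz class,
\[
f=\int e^{i(x-x_*)\cdot\xi-i(t-t_*)|\xi|}\,\widehat{\mathcal A}(\zeta)\,d\zeta,\qquad\xi=N\xi_*+\sqrt N\zeta .
\]
Here $\widehat{\mathcal A}$ is bounded in the Schwartz class and supported in $|\zeta|\le\sqrt N|\xi_*|/2$. The Hessian of the phase in $\zeta$ has size $t-t_*$, and it is definite in the two directions orthogonal to $\xi_*$. Stationary phase bounds the integral by $C\la t\ra^{-1}$. Integration by parts bounds it by $C_l\la\sqrt N|x-x(t)|/\la t\ra\ra^{-l}$ for every $l$. Negative times are treated in the same way. Taking the geometric mean of the two bounds,
\begin{equation}\label{fbound}
|f|\lesssim\la t\ra^{-1/2}\big\la\sqrt N|x-x(t)|/\la t\ra\big\ra^{-l}+N^{-l}\la t\ra^{-1}.
\end{equation}
Derivatives obey the same bound with additional powers of $N$. So $\Box f=(P+\Delta)f$ is $\OO(N^{-\infty})$ for $|t|\ge t_*$, and it vanishes for large $|t|$.

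Let $f_j$ be the packet on the $j$th ray, and set
\[
S_{n,j}(t,y,\theta)=h^{2.3}\sqrt N\,e^{iN\theta}\int_0^{2\pi}e^{-iN\theta'}f_j(t,y,\theta')\,d\theta' .
\]
Then (i) holds. For bounded times,
\begin{equation}\label{Sform}
S_{n,j}=h^{2.3}e^{iN(\theta-\theta(t)+\xi(t)\cdot(y-y(t)))}\mathcal A_j\big(t,\sqrt N(y-y(t))\big)+\OO(h^\infty),
\end{equation}
with $\mathcal A_j$ bounded in the Schwartz class. Since $N^{-1/2}=h^{1.5}$, we get $\|S_{n,j}\|\lesssim h^{3.8}$ and the bounds in $\HH$. The free evolution preserves these bounds.

The ray stays at distance at least $c\la t\ra$ from the axis, so \eqref{fbound} gives $|S_{n,j}|\lesssim h^{2.3}\la t\ra^{-1/2}$. The $L^{10}$ bound follows from $\|S\|_{L^{10}}^5\le\|S\|_{L^\infty}^4\|S\|$. Finally, $\|\varpi S_{n,j}(t)\|\lesssim h^{3.8}\la|y(t)-y^0|/h\ra^{-10}$, and the ray crosses $\Gamma$ at most twice, with nonzero speed. This proves (ii).

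\subsection*{The interaction}
Let $\phi_*=\zeta\omega_2^{-1}e_2$, with $\zeta$ as in (iii). The integral in (iii) is a trigonometric polynomial in $(\alpha_1,\alpha_2,\alpha_3)$. Its maximum modulus is at least the modulus of its coefficient of $\alpha_1\alpha_2\bar\alpha_3$, which is
\[
\int_{J_n}\!\int b\,S_{n,1}S_{n,2}\overline{S_{n,3}}\,\Big(12|\phi_*|^2+6\sum_j|S_{n,j}|^2\Big)\,\bar e_1\,dx\,dt .
\]
The third ray meets $\Gamma$ only at $t=0$, and there the first two rays have different velocities. So, up to $\OO(h^\infty)$, only the region $|t|+|y-y^0|\le N^{-0.49}$ contributes.

Since $\nabla a$ vanishes to third order at $y^0$, in this region the phase in \eqref{Sform} is
\[
N\big(\theta+\xi^j\cdot(y-y^0)-\sigma_jt\big)+o(1).
\]
By \eqref{match} and $\omega_1-N=\OO(h)$, the integrand has constant phase up to $o(1)$. In the variables $\sqrt Nt$ and $\sqrt N(y-y^0)$, the product $\mathcal A_1\mathcal A_2\bar{\mathcal A}_3$ converges in $L^1$ to a positive Gaussian. In the same region, $|\phi_*|^2\sim h^4$, $|S_{n,j}|^2\lesssim h^{4.6}$ and $|e_1|\sim h^{-1}$. The modulus of the coefficient is therefore comparable to
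\[
h^{6.9}\cdot h^4\cdot h^{-1}\cdot N^{-3/2}=h^{14.4}.
\]
This proves (iii). \qed

\end{document}
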